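\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\MS}{\mathbb{A}}
\newcommand{\App}{\mathcal{A}}
\newcommand{\cat}{\mathrm{CAT}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title{On injective metrics for affine buildings and symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which products of symmetric spaces and thick affine buildings are quasi-isometric to an injective metric space, and which groups acting geometrically on them are virtually coarsely injective. Both answers depend only on the Weyl group. As applications, uniform lattices in $\SL_k$ over a local field are not coarsely injective for $k=3$ or $k\geq 5$, which answers a question of Haettel, and there are $\cat(0)$ groups which are not quasi-isometric to any injective space. The last section shows that the two classifications differ in type $A$.
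\end{abstract}

\maketitle

\section{Introduction}

One difficulty with injective metric spaces is that it is hard to show that a non-positively curved group does \emph{not} act geometrically on one. Hoda \cite{Hoda} did this for the crystallographic groups whose point group preserves no $\ell^\infty$-norm. Haettel \cite{Hae22} did it for the locally compact groups $\SL_k(\mathbb K)$, where $\mathbb K$ is a local field and $k=3$ or $k\geq5$. In both cases the acting group contains a finite group of symmetries of a flat. A torsion-free lattice contains no such symmetries, and Haettel left open whether uniform lattices in $\SL_k(\mathbb K)$ are coarsely injective. We show that for these values of $k$ they are not. In fact we settle the question, up to finite index, for all groups acting geometrically on products of symmetric spaces and affine buildings, exotic buildings included.

A second question arises if one forgets the group. Is every $\cat(0)$ group at least quasi-isometric to an injective space? We prove that the answer is no, and we determine exactly which of the above spaces are quasi-isometric to injective ones. To our knowledge these are the first $\cat(0)$ groups for which such a quasi-isometry has been ruled out.

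Injective spaces and their discrete counterparts, the Helly graphs, form a common framework for many kinds of non-positive curvature. Hyperbolic groups \cite{Lang}, cocompactly cubulated groups \cite{CCGHO} and mapping class groups \cite{HHP} all act properly and coboundedly on injective spaces. By work of Haettel \cite{Hae22,Hae24} so do the uniform lattices in most classical groups.

Our starting point is the work of Bennett and Schwer \cite{BS}, which builds on that of Parreau \cite{Parreau}. They showed that an affine building is governed by conditions on germs and on the exchange of half-apartments which do not mention the metric. Consequently every suitable Weyl-invariant metric on the model apartment extends to the building \cite[Theorems 3.3 and 3.5]{BS}. We run this idea backwards. We start from an arbitrary metric on the building and apply their conditions to a \emph{random} apartment. The condition on opposite chambers becomes a statement of stochastic independence. It forces every lattice-invariant metric to look like a Weyl-invariant norm on almost every apartment. The exchange condition gives information even when the metric is not invariant.

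\subsection*{Plan of the paper}
Section~\ref{Sec_Def} fixes the setting. In Section~\ref{Sec_mr} we state the main results and deduce them from the statements proved afterwards. Section~\ref{Sec_frames} contains the facts we need about injective spaces. Random apartments are introduced in Section~\ref{Sec_random}. They are applied to invariant metrics in Section~\ref{Sec_inv} and to arbitrary metrics in Section~\ref{Sec_branch}. The positive results are proved in Sections~\ref{Sec_Helly} and~\ref{Sec_A}.

\section{Definitions and conditions}\label{Sec_Def}

Throughout, $X=X_1\times\dots\times X_m$ carries its $\cat(0)$ metric $d$ and a base point $o$. Each $X_i$ is one of the following:
\begin{itemize}
\item an irreducible symmetric space of non-compact type;
\item an irreducible, thick, locally finite affine building which is \emph{regular}, meaning that each panel of type $s$ lies in $q_s+1\geq3$ alcoves.
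\end{itemize}
Regularity is automatic in dimension at least two.

We write $\MS=\bigoplus\MS_i$ for the model apartment, $n=\dim\MS$ for the rank and $W=\prod W_i$ for the spherical Weyl group. The \emph{type} of $X_i$ is the Coxeter type of $W_i$. Thus $B_k$ includes $C_k$ and $BC_k$, and $A_1=B_1$, $A_3=D_3$. The types $G_2,F_4,E_6,E_7,E_8$ are called \emph{exceptional}.

If $X_i$ is a symmetric space, let $G_i$ be the identity component of its isometry group and let $\Lambda_i$ be any lattice in $\MS_i$. We put $\App_i=G_i$ and regard $g\in\App_i$ as the chart $v\mapsto g\exp(v)o$.

If $X_i$ is a building, then $\MS_i$ is the Coxeter complex of an affine Weyl group $W_i\ltimes\Lambda_i$. We let $G_i$ be the group of type-preserving automorphisms of $X_i$, and $\App_i$ the set of all type-preserving charts $\MS_i\to X_i$.

Put $G=\prod G_i$, $\Lambda=\bigoplus\Lambda_i$ and $\App=\prod\App_i$. The group $G$ has finite index in the isometry group of $X$. The building factors satisfy the following conditions, whose names we take from \cite{BS}.
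\begin{itemize}
\item[(GG)] Two germs of sectors at the same point lie in an apartment.
\item[(CO)] Two sectors with opposite germs at their common tip lie in exactly one apartment.
\item[(EC)] If two apartments meet in a half-apartment, then the two complementary closed halves form an apartment.
\end{itemize}

We also use the following fact. Every asymptotic cone of $X$ is a Euclidean building of dimension $n$ \cite[Section 5]{KL}, and such a building has covering dimension $n$ \cite{Kramer}. Hence:
\begin{itemize}
\item[(Dim)] No asymptotic cone of $X$ contains a topological $(n+1)$-cube.
\end{itemize}

\begin{definition}
A metric space $Y$ is \emph{injective} if every $1$-Lipschitz map from a subset of a metric space to $Y$ has a $1$-Lipschitz extension to the whole space.

It is \emph{coarsely injective} if there is $\delta\geq0$ such that, whenever $d(x_i,x_j)\leq r_i+r_j$ for all $i,j$, the closed balls $B(x_i,r_i+\delta)$ have a common point.

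A group is \emph{coarsely injective} if it acts isometrically, metrically properly and coboundedly on an injective space.
\end{definition}

Injectivity is equivalent to the ball condition with $\delta=0$, and injective spaces are geodesic. A coarsely injective space is coarsely dense in its injective hull, to which all of its isometries extend \cite{Lang,CCGHO,HHP}. So in the definition of a coarsely injective group one may use coarsely injective spaces instead. In particular Helly groups are coarsely injective. A finite product of coarsely injective spaces, with the maximum metric, is coarsely injective.

\begin{definition}
A pseudo-metric space $Z$ is \emph{asymptotically contained} in $Y$ if for every finite $F\subset Z$ there are maps $\psi_j:F\to Y$ and numbers $\lambda_j\to\infty$ such that $d_Y(\psi_jx,\psi_jx')/\lambda_j\to d_Z(x,x')$ for all $x,x'\in F$.
\end{definition}

\section{Main results}\label{Sec_mr}

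The first theorem is a converse to the extension of Weyl-invariant metrics in \cite{BS}. It refers to a natural measure $\mu$ on $\App$, defined in Section~\ref{Sec_random}.

\begin{thm}\label{ThmA}
Let $\Gamma$ act properly and cocompactly on $X$ by elements of $G$. Let $D$ be a $\Gamma$-invariant Borel pseudo-metric on $X$ with $D\leq Cd+C$ for some $C$. Then there is a $W$-invariant seminorm $N$ on $\MS$ such that
$$
\lim_{k\to\infty}\tfrac1k D(f(0),f(kv))=N(v)
$$
for $\mu$-almost every $f\in\App$ and all $v\in\Lambda$. Moreover $(\MS,N)$ is asymptotically contained in $(X,D)$.
\end{thm}

The two classification theorems read as follows.

\begin{thm}\label{ThmB}
For a group $\Gamma$ acting properly and cocompactly by isometries on $X$ the following are equivalent:
\begin{enumerate}
\item\label{b1} Some subgroup of finite index in $\Gamma$ is coarsely injective.
\item\label{b2} There is a $W$-invariant norm $N$ such that $(\MS,N)$ is linearly isometric to $\ell^\infty_n$.
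\item\label{b3} Every $X_i$ has type $B_k$ with $k\geq1$ or type $D_k$ with $k\geq3$.
\item\label{b4} There is a $G$-invariant coarsely injective metric on $X$ which is bi-Lipschitz equivalent to $d$.
\end{enumerate}
\end{thm}

\begin{thm}\label{ThmC}
The space $X$ is quasi-isometric to an injective metric space if and only if no $X_i$ has exceptional type.
\end{thm}

Theorem~\ref{ThmA} is proved in Section~\ref{Sec_inv}. We now explain how the other two follow from it and from the results of the later sections.

\begin{proof}[Proof of Theorem~\ref{ThmB}]
Assume (\ref{b1}). After passing to a subgroup of finite index, $\Gamma$ acts on $X$ by elements of $G$, and it acts properly and coboundedly on an injective space $Y$. By the \v Svarc--Milnor lemma both spaces are quasi-isometric to $\Gamma$.

Fix $y\in Y$ and $R$ such that $\Gamma o$ is $R$-dense in $X$. Put $D(x,x)=0$ and, for $x\neq x'$,
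$$
D(x,x')=\max\{d_Y(\gamma y,\gamma'y) : d(\gamma o,x)\leq R,\ d(\gamma'o,x')\leq R\}.
$$
This is a $\Gamma$-invariant Borel pseudo-metric. It differs by a bounded amount from the pull-back of $d_Y$ under a quasi-isometry $X\to Y$. So the seminorm $N$ of Theorem~\ref{ThmA} is a norm, and $(\MS,N)$ is asymptotically contained in $Y$. Lemmas~\ref{Lem_cube} and~\ref{Lem_norm} now give (\ref{b2}).

Assume (\ref{b2}). The linear isometries of $\ell^\infty_n$ are the signed permutations, so $W$ is a reflection subgroup of $W(B_n)$. Such a subgroup is a product of groups of types $A_{k-1}$, $B_k$ and $D_k$, acting in the standard way, up to signs, on disjoint sets of $k$ coordinates. A block of the first kind has a non-zero fixed vector, while $W$ has none. Since $D_2=B_1\times B_1$, we obtain (\ref{b3}).

That (\ref{b3}) implies (\ref{b4}) follows from Corollary~\ref{Cor_inj} by taking the maximum metric on the product. Finally (\ref{b4}) implies (\ref{b1}) because $G$ has finite index in the isometry group.
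\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
If no factor is exceptional, then each factor is bi-Lipschitz equivalent to a coarsely injective space by Corollary~\ref{Cor_inj} and Proposition~\ref{Prop_A}. Hence $X$ is quasi-isometric to an injective space.

Conversely, let $X$ be quasi-isometric to an injective space, and let $r$ be the rank of $X_1$. Apply Proposition~\ref{Prop_branch}. By Lemmas~\ref{Lem_cube}, \ref{Lem_norm} and~\ref{Lem_wall} there are linear coordinates on $\MS$ in which every reflection hyperplane of $W_1$ has the form $x_i=0$ or $x_i=\pm x_j$.

All these hyperplanes contain the subspace $\MS_2\oplus\dots\oplus\MS_m$, which is their intersection. So they are among the reflection hyperplanes of a parabolic subgroup of $W(B_n)$ of rank $r$. That subgroup is a product of groups of types $A$ and $B$, so its order is at most $2^rr!$. Counting chambers gives $|W_1|\leq 2^rr!$. This fails for the exceptional types:
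$$
\begin{array}{c|ccccc}
 & G_2&F_4&E_6&E_7&E_8\\ \hline
|W_1|&12&1152&51840&2903040&696729600\\
2^rr!&8&384&46080&645120&10321920
\end{array}
$$
The same argument applies to each of the other factors.
\end{proof}

\begin{remark}
For buildings, and for the symmetric spaces of the classical groups, the implication from (\ref{b3}) to (\ref{b4}) is due to Haettel \cite{Hae22,Hae24}; see \cite{CCGHO} for buildings of type $\widetilde C_k$. We include a short uniform proof, which also covers $E_{6(-14)}$ and $E_{7(-25)}$ and which we need for type $A$.

The idea of passing to a stable norm which has to be $\ell^\infty$ is Hoda's \cite{Hoda}. Branching flats were used as an obstruction to coarse medians and to cubulations in \cite{Hae16,MP}. Linear maps which send walls to walls are central to the work of Fisher and Whyte on quasi-isometric embeddings \cite{FW}. The remaining borrowed ideas are credited where they occur.
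\end{remark}

\subsection{An application}

The first corollary answers Haettel's question.

\begin{corollary}
Let $\mathbb K$ be a local field and let $k=3$ or $k\geq5$. No uniform lattice in $\SL_k(\mathbb K)$ is coarsely injective, and in particular none is Helly. The same holds for every group acting geometrically on a thick locally finite building of type $\widetilde A_2$. All these groups are nevertheless quasi-isometric to injective spaces.
\end{corollary}

\begin{proof}
The groups act geometrically on an irreducible space of type $A_2$, or of type $A_r$ with $r\geq4$. Apply Theorems~\ref{ThmB} and~\ref{ThmC}.
\end{proof}

Buildings of type $\widetilde A_2$ are systolic complexes, so there are systolic groups which are not virtually Helly. Applying Theorem~\ref{ThmC} to torsion-free uniform lattices in the split groups $G_2(\R)$ and $G_2(\Q_p)$ gives the following.

\begin{corollary}
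There are a closed non-positively curved $8$-manifold and a finite non-positively curved $2$-complex whose fundamental groups are not quasi-isometric to any injective metric space.
\end{corollary}

\section{Frames}\label{Sec_frames}

The following notion is a form of Dress's criterion for the dimension of an injective hull \cite{Dress}; compare \cite{Lang}.

\begin{definition}
A \emph{$k$-frame} in a metric space consists of points $y_i^\pm$ and radii $r_i^\pm>0$, for $1\leq i\leq k$, such that
$$
r_i^++r_i^-=d(y_i^+,y_i^-)\qquad\text{and}\qquad
r_i^\sigma+r_j^\tau>d(y_i^\sigma,y_j^\tau)
$$
for all $i\neq j$ and all signs $\sigma,\tau$.
\end{definition}

\begin{lemma}\label{Lem_cube}
Let $Y$ be injective and quasi-isometric to $X$. Then a metric space which is asymptotically contained in $Y$ has no $(n+1)$-frame.
\end{lemma}

\begin{proof}
Suppose it has one. Approximate the frame in $Y$ and adjust the radii slightly so that the equalities hold. We obtain $\varepsilon>0$, numbers $\lambda_j\to\infty$ and $(n+1)$-frames in $Y$ whose radii are at least $\varepsilon\lambda_j$ and whose strict inequalities hold with margin $2\varepsilon\lambda_j$.

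Fix one of these frames and let $F$ be its set of points. Let $Q$ be the cube $[-\varepsilon\lambda_j,\varepsilon\lambda_j]^{n+1}$ with the maximum metric. Join each $t\in Q$ to $y_i^\pm$ by an edge of length $r_i^\pm\pm t_i$. These lengths are $1$-Lipschitz in $t$. Two edges at the same $t$ have total length at least the distance between their other ends. So the induced path pseudo-metric on $F\sqcup Q$ restricts to the given metric on $F$.

By injectivity there is a $1$-Lipschitz map $\Psi:Q\to Y$ with
$$
d(\Psi(t),y_i^\pm)\leq r_i^\pm\pm t_i.
$$
The two right-hand sides add up to $d(y_i^+,y_i^-)$, so equality holds. Hence $d(\Psi(t),\Psi(t'))\geq|t_i-t_i'|$ for all $i$, and $\Psi$ is an isometric embedding.

Now map these cubes to $X$, rescale by $\lambda_j^{-1}$ and take an ultralimit. This gives a bi-Lipschitz $(n+1)$-cube in an asymptotic cone of $X$, contrary to (Dim).
\end{proof}

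\begin{lemma}\label{Lem_norm}
An $n$-dimensional normed space without $(n+1)$-frames is linearly isometric to $\ell^\infty_n$.
\end{lemma}

\begin{proof}
Call a unit vector smooth if it has only one supporting functional. Smooth vectors are dense in the unit sphere.

Suppose $y_1,\dots,y_{n+1}$ are smooth and their functionals are pairwise non-proportional. Then $\|y_i\pm y_j\|<2$ for $i\neq j$, since otherwise one functional would support both $y_i$ and $\pm y_j$. So the points $\pm y_i$ with all radii equal to $1$ form an $(n+1)$-frame.

Thus at most $n$ functionals occur up to sign. By density the norm is the maximum of their absolute values, and therefore they form a basis of the dual space.
\end{proof}

\begin{lemma}\label{Lem_tree}
A metric space without $2$-frames is $0$-hyperbolic.
\end{lemma}

\begin{proof}
If the four-point condition fails, there are points $1,2,3,4$ with
$$
d_{12}+d_{34}>\max(d_{13}+d_{24},\,d_{14}+d_{23}).
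$$
So we can choose real numbers $r_1,r_3$ with
$$
d_{13}<r_1+r_3<d_{12}+d_{34}-d_{24},\qquad d_{14}-d_{34}<r_1-r_3<d_{12}-d_{23}.
$$
Put $r_2=d_{12}-r_1$ and $r_4=d_{34}-r_3$. The four strict inequalities of a frame with pairs $\{1,2\}$ and $\{3,4\}$ then hold. Moreover $2r_1+d_{34}>d_{13}+d_{14}\geq d_{34}$, so $r_1>0$. The other radii are positive for the same reason.
\end{proof}

The next lemma restricts the directions along which flats can branch.

\begin{lemma}\label{Lem_wall}
Let $Z$ have no $(n+1)$-frame and let $\nu\in\R^n$ be non-zero. Suppose $\iota,\iota':\ell^\infty_n\to Z$ are isometric embeddings such that $\iota(x)=\iota'(x)$ if and only if $\nu\cdot x\geq0$. Then $\nu$ is proportional to some $e_i$ or $e_i\pm e_j$.
\end{lemma}

\begin{proof}
After a signed permutation and a rescaling we have $\nu_1=\|\nu\|_\infty=1$. We assume that $\nu$ is not of the form $e_1\pm e_j$ and prove that $\nu=e_1$.

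By assumption $|\nu_j|<\sum_{i\neq j}|\nu_i|$ for every $j\geq2$. So there are vectors $y_j^\pm$ with $\nu\cdot y_j^\pm>0$ whose $j$-th coordinate is $\pm1$ and whose other coordinates lie in $(-1,1)$. The maps $\iota$ and $\iota'$ agree on these vectors. We have $\|y_j^+-y_j^-\|_\infty=2$, and $\|y_j^\sigma-y_k^\tau\|_\infty<2$ for $j\neq k$.

Let $x$ be close to $0$ with $T=-\nu\cdot x>0$. For $0\leq t\leq T$ put
$$
p(t)=\iota(x+(T-t)e_1),\qquad p'(t)=\iota'(x+(T-t)e_1).
$$
Then $p(0)=p'(0)$, and $p(t)\neq p'(t)$ for $t>0$. Let $E$ be the union of these two segments.

If $x$ is small enough, every point of $E$ has distance exactly $r_j^\pm=1\mp x_j$ from $\iota(y_j^\pm)$, and the points $\iota(y_j^\pm)$ with these radii form an $(n-1)$-frame. Adding a $2$-frame contained in $E$ would produce an $(n+1)$-frame. So $E$ is $0$-hyperbolic by Lemma~\ref{Lem_tree}.

Put $\varphi(x)=d(\iota(x),\iota'(x))$. The Gromov product of $p(T)$ and $p'(T)$ at $p(0)$ is $s=T-\varphi(x)/2$. By $0$-hyperbolicity $p(s)=p'(s)$, so $s=0$. Hence $\varphi(x)=-2\,\nu\cdot x$ on a non-empty open set. But $\varphi$ is $2$-Lipschitz for the $\ell^\infty$-norm. Therefore $\|\nu\|_1\leq1$, that is $\nu=e_1$.
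\end{proof}

\section{Random apartments}\label{Sec_random}

We begin with a weak form of the shape theorem of first passage percolation; compare \cite{Bjorklund}.

\begin{lemma}\label{Lem_shape}
Let $\Delta$ be a random pseudo-metric on $\Lambda$ whose law is translation invariant and which satisfies $\Delta(v,w)\leq C|v-w|+C$. Almost surely the limits
$$
N_\Delta(v)=\lim_k\Delta(0,kv)/k,\qquad v\in\Lambda,
$$
exist and extend to a seminorm on $\MS$. There is a subsequence $(k_j)$ of $(j!)$, depending only on the law of $\Delta$, such that almost surely
\begin{equation}\label{eq_two}
\Delta(k_jv,k_jw)/k_j\to N_\Delta(v-w)\qquad\text{for all }v,w\in\Q\Lambda.
\end{equation}
\end{lemma}

\begin{proof}
The limits exist by Kingman's subadditive ergodic theorem \cite{Kingman}. They extend to $\Q\Lambda$ by positive homogeneity. Translating $\Delta$ by a fixed vector changes $\Delta(0,kv)$ by a bounded amount, so it does not change $N_\Delta$.

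It follows that, for $k$ sufficiently divisible, $\Delta(kw,kv)/k-N_\Delta(v-w)$ has the same law as $\Delta(0,k(v-w))/k-N_\Delta(v-w)$. The latter tends to $0$ in probability. A diagonal argument gives \eqref{eq_two}.

By \eqref{eq_two} the function $N_\Delta$ is symmetric and subadditive. Since $N_\Delta(v)\leq C|v|$, it extends to a seminorm.
\end{proof}

We now define $\mu=\bigotimes\mu_i$. For a symmetric factor $\mu_i$ is a Haar measure on $G_i$. For a building factor we use the uniform measure on charts, which for type $\widetilde A_2$ appears in \cite{BCL}. We recall its construction.

Let $X_i$ be a building. A set of alcoves in $\MS_i$ is \emph{convex} if it is an intersection of half-apartments. A wall \emph{cuts} the set if the set has alcoves on both sides of it. A map from a set of alcoves to $X_i$ is an \emph{isometry} if it preserves the Weyl distance. Every isometry extends to a chart \cite[Theorem 5.73]{AB}, and two charts which agree on a set agree on its convex hull.

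For a wall $H$ put $q_H=q_s$, where $s$ is the type of a panel in $H$. This is well defined because conjugate generators have the same parameter.

\begin{lemma}\label{Lem_count}
Let $K\subset K'$ be non-empty finite convex sets of alcoves. Every isometry $g:K\to X_i$ has exactly $\prod q_H$ isometric extensions to $K'$, where $H$ runs over the walls which cut $K'$ but not $K$.
\end{lemma}

\begin{proof}
If $K\neq K'$, choose $c\in K'\setminus K$ adjacent to some $c_1\in K$, and let $H$ be the wall between them. Some half-apartment contains $K$ but not $c$, and its wall must be $H$. So $H$ is the only wall which cuts the convex hull $K''$ of $K\cup\{c\}$ but not $K$.

Every alcove of $K$ is closer to $c_1$ than to $c$. Hence each of the $q_H$ alcoves other than $g(c_1)$ which contain the corresponding panel of $g(c_1)$ is an admissible image of $c$. Each choice extends uniquely to $K''$. Now use induction on the number of walls.
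\end{proof}

By Lemma~\ref{Lem_count} there is a unique Radon measure $\mu_i$ on $\App_i$ with
$$
\mu_i\{f: f|_K=g\}=\prod_{H\text{ cuts }K}q_H^{-1}
$$
for all non-empty finite convex $K$ and all isometries $g:K\to X_i$. It is invariant under $G_i$ and under pre-composition with the affine Weyl group.

Let $S$ be the fundamental sector and $\bar S=-S$. Let $c_0\subset S$ and $\bar c_0\subset\bar S$ be the alcoves at the origin. The following is a measured version of (CO).

\begin{lemma}\label{Lem_CO}
Conditionally on $f(c_0)$ and $f(\bar c_0)$, the restrictions $f|_S$ and $f|_{\bar S}$ are independent. The conditional law of $f|_S$ depends only on $f(c_0)$.
\end{lemma}

\begin{proof}
Let $K\subset S$ and $\bar K\subset\bar S$ be finite convex sets containing $c_0$ and $\bar c_0$ respectively. Let $\widehat K$ be the convex hull of their union. The walls which cut $\widehat K$ fall into three disjoint families:
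\begin{itemize}
\item the walls through the origin, which are those cutting the convex hull of $\{c_0,\bar c_0\}$;
\item the walls cutting $K$;
\item the walls cutting $\bar K$.
\end{itemize}

Prescribe $f(c_0)$ and $f(\bar c_0)$. Let $a$ and $\bar a$ be the numbers of isometries on $K$ and on $\bar K$ with the prescribed value. By Lemma~\ref{Lem_count} there are $a\bar a$ isometries on $\widehat K$ with both prescribed values, and they are equally likely. Each is determined by its restrictions to $K$ and $\bar K$. So the pair of restrictions is uniformly distributed among all $a\bar a$ pairs.
\end{proof}

\section{Invariant metrics}\label{Sec_inv}

The proof below is a version of Hopf's argument, with Lemma~\ref{Lem_CO} providing the product structure.

\begin{proof}[Proof of Theorem~\ref{ThmA}]
The group $\Gamma$ acts properly and cocompactly on $\App$ and preserves $\mu$. So $\mu$ induces a finite measure on $\Gamma\backslash\App$. This measure is invariant under pre-composition with translations in $\Lambda$.

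Apply Lemma~\ref{Lem_shape} to $\Delta_f(v,w)=D(f(v),f(w))$. For almost every $f\in\App$ we obtain a seminorm $N_f$ satisfying \eqref{eq_two}. In particular $(\MS,N_f)$ is asymptotically contained in $(X,D)$. It remains to show that $N_f$ is almost everywhere constant and $W$-invariant.

By Fubini's theorem it suffices to fix almost any charts in all factors but one, say $X_1$, and to prove that $N_f$ is almost everywhere constant and $W_1$-invariant as a function of $f\in\App_1$.

Let $S$ be the fundamental sector of $\MS_1$, and let $\MS'$ be the sum of the other $\MS_i$. Every vector of $\Q\Lambda$ is a difference of two rational vectors in $S\times\MS'$. By \eqref{eq_two}, therefore, $N_f$ is determined by $f|_S$, and it is unchanged if $f|_S$ is moved a bounded distance. The same is true for $\bar S$.

\emph{Case 1: $X_1$ is a symmetric space.} Let $U$ and $\bar U$ be the unipotent subgroups of the positive and of the negative roots. For $u\in U$ the charts $f$ and $fu$ are at bounded distance on $S$. Hence $N_{fu}=N_f$ almost everywhere, and likewise for $u\in\bar U$. These two groups generate $G_1$, so $N_f$ is almost everywhere constant.

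If $\dot w\in G_1$ fixes $o$ and represents $w\in W_1$, then $N_{f\dot w}=N_f\circ w$. So the constant is $W_1$-invariant.

\emph{Case 2: $X_1$ is a building.} By Lemma~\ref{Lem_CO}, given $f(c_0)$ and $f(\bar c_0)$, the seminorm $N_f$ is a function of each of two independent variables. Hence it is almost surely constant. By the second statement of that lemma, the constant depends only on $f(c_0)$. Thus there are seminorms $N^c$, indexed by the alcoves $c$ of $X_1$, with $N_f=N^{f(c_0)}$ almost everywhere.

Let $s$ be a Coxeter generator of the affine Weyl group and let $\bar s\in W_1$ be its linear part. Then $N_{f\circ s}=N_f\circ\bar s$ almost everywhere. Any two distinct $s$-adjacent alcoves $c,c'$ occur as $f(c_0),f(sc_0)$ for a set of charts of positive measure. Hence
$$
N^{c'}=N^c\circ\bar s .
$$
By thickness there is a third alcove $c''$ at the same panel. Then $N^c=N^{c''}\circ\bar s=N^{c'}$, and so $N^c=N^c\circ\bar s$.

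The building is gallery connected and the elements $\bar s$ generate $W_1$. It follows that $N^c$ is independent of $c$ and $W_1$-invariant.
\end{proof}

\section{Branching apartments}\label{Sec_branch}

Without a lattice we produce translation invariance by averaging, in the spirit of Shalom's treatment of quasi-isometries of amenable groups \cite{Shalom}. Let $\Phi^+$ be the set of positive roots of $X_1$, regarded as linear forms on $\MS$.

\begin{prop}\label{Prop_branch}
Let $\psi:X\to Y$ be a quasi-isometric embedding. Then there are a norm $N$ on $\MS$, a metric space $Z$ asymptotically contained in $Y$, and isometric embeddings $\iota_0$ and $\iota_\alpha$, $\alpha\in\Phi^+$, of $(\MS,N)$ into $Z$ such that
$$
\iota_\alpha(v)=\iota_0(v)\iff\alpha(v)\geq0 .
$$
\end{prop}

\begin{proof}
Choose a F\o lner sequence $(Q_R)_{R\geq1}$ of finite subsets of $\Lambda$ on which all $\alpha\in\Phi^+$ are negative. Suitable translates of large boxes will do.

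\emph{Step 1: random exchange.} For each $R$ we construct jointly distributed random charts $f$ and $f_{z,\alpha}$, for $z\in Q_R$ and $\alpha\in\Phi^+$, with the following properties.
\begin{enumerate}
\item[(i)] The laws of $f$ and $f_{z,\alpha}$ differ by at most $1/R$ in total variation.
\item[(ii)] The distance $d(f(z+v),f_{z,\alpha}(z+v))$ is at most $C$ if $\alpha(v)\geq0$, and at least $C^{-1}|\alpha(v)|-C$ if $\alpha(v)<0$.
\end{enumerate}
Here $C$ is independent of $R$, $z$ and $\alpha$. In the factors $X_2,\dots,X_m$ all these charts are equal to one fixed chart. So we only describe them in $X_1$.

Suppose $X_1$ is a building. Let $f$ have law $\mu_1$, conditioned on a fixed value of $f(c_0)$. Consider the wall $H=\{\alpha=\alpha(z)\}$. The half-apartment $H^+=\{\alpha\geq\alpha(z)\}$ contains $c_0$. Fix an alcove $c$ outside $H^+$ with a panel in $H$. By Lemma~\ref{Lem_count}, given $f|_{H^+}$, the alcove $f(c)$ is uniformly distributed among $q_H\geq2$ possibilities.

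Choose $c'$ uniformly among the possibilities other than $f(c)$. Then choose $f_{z,\alpha}$ according to the law of $f$, conditioned to agree with $f$ on $H^+$ and to send $c$ to $c'$. Given $f|_{H^+}$, the alcove $c'$ is again uniformly distributed. Thus $f_{z,\alpha}$ has the same law as $f$, which gives (i).

The two apartments meet exactly in $f(H^+)$. By (EC) their other halves form an apartment. Hence $d(f(x),f_{z,\alpha}(x))=2\,d(x,H)$ for $x\notin H^+$, which gives (ii).

Suppose $X_1$ is a symmetric space. Fix a non-zero vector $E_\alpha$ in each positive root space, and put
$$
u_{z,\alpha}=\exp(z)\exp(E_\alpha)\exp(-z).
$$
For fixed $R$ these finitely many elements generate a nilpotent, hence amenable, group. So there is a finite subset $\Omega$ of that group with $|\Omega u_{z,\alpha}\setminus\Omega|\leq|\Omega|/R$ for all $z$ and $\alpha$.

Let $f$ be uniform in $\Omega$ and put $f_{z,\alpha}=fu_{z,\alpha}$. Then (i) holds. The distance in (ii) equals $d(o,\exp(e^{-\alpha(v)}E_\alpha)o)$. It is bounded for $\alpha(v)\geq0$ and grows linearly in $|\alpha(v)|$ for $\alpha(v)<0$.

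\emph{Step 2: passing to the limit.} Put $I=\{0\}\cup\Phi^+$ and $f_{z,0}=f$. Choose $z\in Q_R$ uniformly and independently of the charts. Define a random pseudo-metric on $\Lambda\times I$ by
$$
\Delta_R((v,i),(w,j))=d_Y\bigl(\psi f_{z,i}(z+v),\ \psi f_{z,j}(z+w)\bigr).
$$
After enlarging $C$ it satisfies the following bounds.
\begin{enumerate}
\item[(a)] On each sheet $\Lambda\times\{i\}$ it lies between $C^{-1}|v-w|-C$ and $C|v-w|+C$.
\item[(b)] The distance from $(v,0)$ to $(v,\alpha)$ is at most $C$ if $\alpha(v)\geq0$, and at least $C^{-1}|\alpha(v)|-C$ if $\alpha(v)<0$.
\end{enumerate}
The pseudo-metrics with these bounds form a compact metrizable space under pointwise convergence. Let $\Delta$ be a random pseudo-metric whose law is a weak accumulation point of the laws of the $\Delta_R$.

Almost surely $\Delta$ satisfies (a) and (b), and it is a pointwise limit of pseudo-metrics pulled back from $Y$. By the F\o lner property, its restriction to the sheet $\Lambda\times\{0\}$ has a translation invariant law. By (i), its restriction to every other sheet has that same law.

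\emph{Step 3: rescaling.} Apply Lemma~\ref{Lem_shape}, and fix an outcome $\Delta$ with the above properties for which \eqref{eq_two} holds on every sheet. Pass to a subsequence of $(k_j)$ along which
$$
\Delta((k_jv,i),(k_jw,i'))/k_j
$$
converges for all $v,w\in\Q\Lambda$ and $i,i'\in I$. Let $Z$ be the metric completion of the limit pseudo-metric space. It is asymptotically contained in $Y$.

By (a) the $i$-th sheet gives an isometric embedding $\iota_i:(\MS,N_i)\to Z$ for some norm $N_i$. By (b), $\iota_\alpha(v)=\iota_0(v)$ if and only if $\alpha(v)\geq0$. Two norms which induce the same metric on a half-space are equal. So all the $N_i$ coincide.
\end{proof}

\section{Verifying the Helly property}\label{Sec_Helly}

In this section $M$ is either a factor $X_i$ of type $B_k$ or $D_k$, or $M=X_i\times\R$ with $X_i$ of type $A_{k-1}$. In both cases the model apartment is the Euclidean space $\R^k$, and the Weyl group preserves $E=\{\pm e_1,\dots,\pm e_k\}$. In the second case it permutes the coordinates, and the factor $\R$ is the diagonal.

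Let $\Xi$ be the set of ideal points of $M$ represented by rays which have a direction in $E$ in some chart. It is compact in the cone topology. Any two ideal points lie at the boundary of a common apartment. So the Tits angle between two points of $\Xi$ is $0$, $\pi/2$ or $\pi$.

Let $b_\xi$ be the Busemann function of $\xi$ with $b_\xi(o)=0$, and put
$$
d_\infty(x,z)=\max_{\xi\in\Xi}\,\bigl(b_\xi(z)-b_\xi(x)\bigr).
$$
Suppose $x$ and $z$ differ by the vector $v$ in a chart. We claim that $d_\infty(x,z)=\|v\|_\infty$.

Indeed, along the geodesic from $z$ to $x$ the right derivative of $-b_\xi$ is the cosine of the angle between the geodesic and the ray to $\xi$. The map which sends a direction to its type does not increase angles. So this cosine is at most $\|v\|_\infty/|v|$, which gives $d_\infty(x,z)\leq\|v\|_\infty$. Equality is attained for a suitable $\xi$ at the boundary of the chart.

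Hence $d_\infty$ is a $G_i$-invariant metric, and $d/\sqrt k\leq d_\infty\leq d$.

\begin{prop}\label{Prop_horo}
There is $\delta\geq0$, equal to $0$ if $X_i$ is a building, with the following property. Let $\varphi:\Xi\to\R$ be bounded and lower semicontinuous, and suppose that
\begin{equation}\label{eq_pair}
\varphi(\xi)+\varphi(\xi')\geq\inf_M\,(b_\xi+b_{\xi'})\qquad\text{for all }\xi,\xi'\in\Xi.
\end{equation}
Then there is $z\in M$ with $b_\xi(z)\leq\varphi(\xi)+\delta$ for all $\xi\in\Xi$.
\end{prop}

\begin{proof}
The function $F(z)=\max_\xi(b_\xi(z)-\varphi(\xi))$ is continuous, and $F(z)\geq d_\infty(o,z)-\sup\varphi$. So it attains its minimum at some point $z$. Call $\xi$ \emph{active} if it realizes the maximum at $z$. The active points form a non-empty compact set.

We claim that no geodesic segment $(z_t)$ starting at $z$ makes an acute angle with all rays from $z$ to active points. Suppose one does. Then for every $\xi\in\Xi$, active or not, there is $t>0$ with $b_\xi(z_t)-\varphi(\xi)<F(z)$. This inequality persists for nearby $\xi$ by semicontinuity, and then for all smaller positive $t$ by convexity. Compactness of $\Xi$ gives $F(z_t)<F(z)$ for small $t$, a contradiction.

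We now find active points $\xi,\xi'$ which are joined by a geodesic line passing within distance $\delta$ of $z$. This suffices. The function $b_\xi+b_{\xi'}$ is $2$-Lipschitz and attains its infimum on such a line, so \eqref{eq_pair} gives
$$
2F(z)=b_\xi(z)+b_{\xi'}(z)-\varphi(\xi)-\varphi(\xi')\leq2\delta .
$$

\emph{Buildings.} By local finiteness the rays to active points have finitely many directions $w_1,\dots,w_p$ at $z$. By (GG) the angle between two of them is $\pi/2$ or $\pi$.

Suppose the angle $\pi$ does not occur. Let $w$ be the barycentre of the unit vectors $w_j$ in the tangent cone at $z$, which is $\cat(0)$. The functions $-\langle\,\cdot\,,w_j\rangle$ are Busemann functions of this cone, hence convex. Jensen's inequality \cite{Sturm} gives
$$
\langle w,w_j\rangle\geq\frac1p\sum_l\langle w_l,w_j\rangle=\frac1p>0
$$
for all $j$. This contradicts the claim. So two of the rays have opposite germs. As in (CO), they form a line through $z$.

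\emph{Symmetric spaces.} By the claim, $0$ lies in the convex hull of the unit vectors at $z$ which point to active points. Put $L=\dim M$. By Carath\'eodory's theorem $0=\sum t_jw_j$ is a convex combination of at most $L+1$ such vectors. Take the inner product with a vector $w_j$ whose coefficient is largest. This shows that $\langle w_j,w_l\rangle\leq-1/L$ for some $l$.

Consider the set of pairs in $\Xi\times\Xi$ whose angle at $z$ is at least $\arccos(-1/L)$. It is compact. Each of its pairs has Tits angle greater than $\pi/2$, hence equal to $\pi$. The opposite pairs form finitely many open $G_i$-orbits in $\Xi\times\Xi$, and a compact subset of such an orbit is the image of a compact subset of $G_i$. So every pair in our set is joined by a line within a bounded distance $\delta$ of $z$. By homogeneity $\delta$ does not depend on $z$.
\end{proof}

\begin{corollary}\label{Cor_inj}
The space $(M,d_\infty)$ is coarsely injective. It is injective if $X_i$ is a building.
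\end{corollary}

\begin{proof}
Closed balls are compact, so it suffices to consider finitely many points $x_j$ and radii $r_j$ with $d_\infty(x_j,x_l)\leq r_j+r_l$. Put
\begin{equation}\label{eq_phi}
\varphi(\xi)=\min_j\,(b_\xi(x_j)+r_j).
\end{equation}
Condition \eqref{eq_pair} holds because
$$
b_\xi(x_j)+r_j+b_{\xi'}(x_l)+r_l\geq b_\xi(x_l)+b_{\xi'}(x_l).
$$
The point $z$ given by Proposition~\ref{Prop_horo} satisfies $d_\infty(x_j,z)\leq r_j+\delta$ for all $j$.
\end{proof}

\section{Sharpness in type $A$}\label{Sec_A}

We finish by showing that the obstruction of Theorem~\ref{ThmB} disappears in type $A$ once the group is forgotten. The metric we construct depends on two ideal points. Its pattern of walls is the one used in the $AN$-maps of Fisher and Whyte \cite{FW}.

\begin{prop}\label{Prop_A}
Let $X_i$ have type $A_{k-1}$. Then $X_i$ is bi-Lipschitz equivalent to a coarsely injective space, which is injective if $X_i$ is a building.
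\end{prop}

\begin{proof}
Let $M=X_i\times\R$. In one apartment choose $\xi,\eta\in\Xi$ with directions $e_1$ and $-e_2$, and put
$$
Z=\{z\in M: b_\xi(z)=b_\eta(z)\}.
$$
Translation by $t(1,\dots,1)$ along the factor $\R$ moves points by $|t|$ in $d_\infty$. It changes $b_\xi$ by $-t$ and $b_\eta$ by $t$. Hence $Z$ is the graph of a Lipschitz function on $X_i$, and $(Z,d_\infty)$ is bi-Lipschitz equivalent to $X_i$.

Since $Z$ is closed in $M$, it again suffices to consider finitely many $x_j\in Z$ with $d_\infty(x_j,x_l)\leq r_j+r_l$. Put
$$
h=\max_j\,(b_\xi(x_j)-r_j)=\max_j\,(b_\eta(x_j)-r_j).
$$
Define $\varphi$ by \eqref{eq_phi}. Let $\varphi'$ be equal to $\min(\varphi,h)$ at $\xi$ and $\eta$, and equal to $\varphi$ elsewhere. It is bounded and lower semicontinuous.

We check \eqref{eq_pair} for $\varphi'$. If both points belong to $\{\xi,\eta\}$, the infimum is $-\infty$. For any $\zeta\in\Xi$ and any $j$ we have
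$$
h+b_\zeta(x_j)+r_j\geq b_\xi(x_j)+b_\zeta(x_j),
$$
and the same holds with $\eta$ in place of $\xi$. Together with \eqref{eq_pair} for $\varphi$, this covers all other pairs.

Proposition~\ref{Prop_horo} now gives $z\in M$ with $d_\infty(x_j,z)\leq r_j+\delta$ for all $j$ and with $b_\xi(z),b_\eta(z)\leq h+\delta$. The first set of inequalities implies $b_\xi(z),b_\eta(z)\geq h-\delta$. So a translation along $\R$ of $d_\infty$-length at most $\delta$ moves $z$ into $Z$. The resulting point lies in all the balls $B(x_j,r_j+2\delta)$.
\end{proof}

\end{document}
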